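\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{proposition}[theorem]{\indent\sc Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{\indent\sc Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\ho}{\widehat\omega}
\newcommand{\jq}{\langle q\rangle}
\newcommand{\tr}{\operatorname{tr}}
\title{A necessary and sufficient condition for global stability of two-component systems of quasi-linear wave equations in $3$D}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine which diagonal systems of two quasi-linear wave equations in three space dimensions, with derivative nonlinearities, have global solutions for all data of small size $\e$, with generalized energy growing at most like $t^{C\e}$. The answer is an explicit algebraic condition. If some quasi-linear term violates the null condition, the criterion coincides with the weak null condition and singles out the systems of Hidano and Yokoyama. Otherwise it admits systems outside the previously known classes, but it is strictly stronger than the weak null condition, and it cannot be read off from the asymptotic system. We give a stable system for which the addition of one classical null form produces growth of size $\exp(t^{c\e})$.
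\end{abstract}

\section{Introduction}
In \cite{HY}, Hidano and Yokoyama investigated small solutions $u=(u_1,u_2)$ of diagonal systems of the type
\begin{equation}\label{sys}
\Box u_i+h_i^{\alpha\beta}(\p u)\p^2_{\alpha\beta}u_i+H_i(\p u)=0,\qquad t>0,\ x\in\R^3,\ i=1,2,
\end{equation}
with data in $C_0^\infty(\R^3)$. Here $\Box=\p_t^2-\Delta$, $\p_0=\p_t$, repeated Greek indices are summed from $0$ to $3$, $h_i^{\alpha\beta}=h_i^{\beta\alpha}$, and
\begin{equation}\label{taylor}
\begin{split}
h_i^{\alpha\beta}(\p u)&=\sum_jG_i^{j,\alpha\beta\gamma}\p_\gamma u_j+O(|\p u|^2),\\
H_i(\p u)&=\sum_{j\le k}H_i^{jk,\alpha\beta}(\p_\alpha u_j)(\p_\beta u_k)+O(|\p u|^3).
\end{split}
\end{equation}
For $\om\in S^2$ and $V\in\R^2$ we put $\ho=(-1,\om)$ and
\[
A_{ij}(\om)=\frac12G_i^{j,\alpha\beta\gamma}\ho_\alpha\ho_\beta\ho_\gamma,\qquad
B_{\om,i}(V)=-\frac12\sum_{j\le k}H_i^{jk,\alpha\beta}\ho_\alpha\ho_\beta V_jV_k .
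\]
Thus $B_\om=(B_{\om,1},B_{\om,2})$ is a quadratic vector field on $\R^2$. The null condition of Christodoulou \cite{Ch} and Klainerman \cite{Kl} says that $A$ and $B$ vanish identically. Solutions are measured by
\[
W_\kappa(u(t))=\sum_{|a|\le\kappa-1}\|\p Z^au(t)\|_{L^2(\R^3)},
\]
where $Z^a$ is a product of $|a|$ of the fields $\p_\alpha$, $\Omega_{jk}=x_j\p_k-x_k\p_j$, $L_k=x_k\p_t+t\p_k$, $S=t\p_t+x\cdot\nabla$. At $t=0$, higher time derivatives are computed from the equations. The main result of \cite{HY} contains the following statement.

\begin{theorem}[Hidano--Yokoyama]\label{thmHY}
Suppose that the remainders in \eqref{taylor} vanish and that, for all $\om\in S^2$,
\begin{equation}\label{HY}
A_{11}=A_{12}=A_{22}=0,\qquad B_{\om,1}\equiv0,\qquad B_{\om,2}(0,1)=0.
\end{equation}
Let $0<\delta<1/6$. There are $C,\e>0$, independent of the support of the data, such that the solution is global whenever $W_4(u(0))<\e$, and
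\[
W_4(u_1(t))+(1+t)^{-\delta}W_4(u_2(t))\le CW_4(u(0)).
\]
\end{theorem}

Our aim is to find all the systems \eqref{sys} whose small solutions are global and grow slowly. Dividing the $i$-th equation by $1+h_i^{00}$ changes neither $A$ nor $B$, so from now on we assume $h_i^{00}=0$. The identity $h_1\equiv h_2$ then means that the two equations have the same light cones. It holds in particular for semi-linear systems. We suppose that $h_i$ and $H_i$ are real analytic near the origin, and we fix a small ball $\mathcal U\subset\R^8$ about the origin on which $\sum|h_i^{\alpha\beta}|\le1/10$. A solution is always smooth and compactly supported in $x$, with $\p u\in\mathcal U$.

Fix an integer $\kappa\ge8$. We call \eqref{sys} \emph{globally stable} if there are $C,\e_0>0$ such that, for $0<\e\le\e_0$, all data in $C_0^\infty$ with $W_\kappa(u(0))\le\e$ give a global solution satisfying
\begin{equation}\label{stable}
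W_\kappa(u(t))\le C\e(1+t)^{C\e},\qquad t\ge0.
\end{equation}
This is the type of bound that Lindblad and Rodnianski \cite{LR10} obtained for the Einstein equations. It is also the bound predicted by H\"ormander's asymptotic system \cite{Ho}. In the variables $r=|x|$, $s=\log t$, $q=r-t$, $\om=x/r$ and $V=r\p_tu$, that system reads
\begin{equation}\label{asy}
\p_sV_i+\sum_jA_{ij}(\om)V_j\,\p_qV_i=B_{\om,i}(V),\qquad i=1,2.
\end{equation}
The \emph{weak null condition} \cite{LR03} requires that the solutions of \eqref{asy} be global and grow, together with their derivatives, at most exponentially in $s$. Our main result is:

\begin{theorem}\label{main}
The system \eqref{sys} is globally stable if and only if one of the following conditions holds.

{\rm (I)} The identities \eqref{HY} hold, possibly after exchanging $u_1$ and $u_2$.

{\rm (II)} We have $A\equiv0$, and there is $K\ge1$ with the following property. For each $\om\in S^2$ there are a linear form $\ell$ with $|\ell|=1$ and a real $2\times2$ matrix $M$ such that $B_\om(V)=\ell(V)MV$,
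\begin{equation}\label{S}
(\tr M)^2\le\Bigl(4-\frac1K\Bigr)\det M,
\end{equation}
and, unless $h_1\equiv h_2$,
\begin{equation}\label{D}
|\ell M|\,|M_{11}-M_{22}|\le K\sqrt{\det M}.
\end{equation}

Moreover, if $A\not\equiv0$, then global stability is equivalent to the weak null condition.
\end{theorem}

Here $\ell M$ is the form $V\mapsto\ell(MV)$. Condition \eqref{S} confines the eigenvalues of $M$ to a fixed closed double sector about the imaginary axis, and it allows $M$ to be nilpotent. No continuity of $\ell$ or $M$ in $\om$ is required. The criterion does not depend on $\kappa$, and we have not tried to reach the value $\kappa=4$ of Theorem \ref{thmHY}.

Two examples illustrate (II). The system
\begin{equation}\label{ex1}
\Box u_1=(\p_tu_1)(\p_tu_2),\qquad \Box u_2=-(\p_1u_1)^2
\end{equation}
has $\ell(V)=V_1$ and $2M=\left(\begin{smallmatrix}0&1\\-\om_1^2&0\end{smallmatrix}\right)$. It is globally stable, and it remains so when null forms and higher-order terms are added within the class \eqref{sys}. On the other hand,
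\begin{equation}\label{ex2}
\begin{cases}
\Box u_1=(\p_tu_2)(\p_tu_2-\p_1u_1),\\
\Box u_2=-(\p_tu_2)(\p_1u_2)-(\p_tu_1+\p_3u_1)(\p_tu_2+\p_3u_2)
\end{cases}
\end{equation}
has $\ell(V)=V_2$, and the eigenvalues of $2M$ are $\om_1\pm i(1-\om_3)$. No single $K$ works near $\om=(0,0,1)$, so \eqref{ex2} is not globally stable. Yet the solutions of its asymptotic system obey an exponential bound uniformly in $\om$ (Remark \ref{remex}).

Condition \eqref{D} shows that terms which are invisible in \eqref{asy} can decide the question of stability. The effect can be much larger than any power of $t$.

\begin{theorem}\label{growth}
Consider the system
\begin{equation}\label{ex3}
\begin{cases}
\Box u_1=2(\p_tu_1-\p_tu_2)\p_tu_2+\bigl\{(\p_1u_1)(\p_2\p_tu_1)-(\p_2u_1)(\p_1\p_tu_1)\bigr\},\\
\Box u_2=2(\p_tu_1-\p_tu_2)\p_tu_2.
\end{cases}
\end{equation}
It satisfies the weak null condition, and it becomes globally stable if the null form in braces is deleted. Nevertheless, there is $c>0$ such that, for every sufficiently small $\e>0$ and every $T\ge T(\e)$, it has a solution on $[0,T]$ with
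\[
W_\kappa(u(0))\le\e,\qquad W_\kappa(u(T))\ge\exp(T^{c\e}).
\]
\end{theorem}

\begin{remark}
When (I) and (II) both fail, we prove that some small solutions either cease to exist or violate \eqref{stable}. We do not prove blow-up in finite time, and our data are not supported in a fixed ball. Thus the conjecture that the weak null condition implies global existence is proved here for \eqref{sys} when $A\not\equiv0$, while for $A\equiv0$ we disprove only its quantitative form.
\end{remark}

Let us compare these results with earlier ones. John \cite{Jo} showed that quadratic terms violating the null condition may cause blow-up of small solutions. Sufficient conditions lying between the null condition and the weak null condition have been found along two lines. One assumes a triangular structure; see Alinhac \cite{Al06}, Katayama \cite{Ka}, Keir \cite{Ke1}, and \cite{HY}, \cite{HZ}. The other assumes a mechanism that keeps the solutions of \eqref{asy} bounded; see Katayama, Matoba and Sunagawa \cite{KMS} and Keir \cite{Ke2}. The system \eqref{ex1} belongs to neither, since $B_\om$ has no linear first integral for $\om_1\ne0$ and has unbounded trajectories for $\om_1=0$. For scalar weak null equations we refer to \cite{Li}, \cite{DP}, and for sharp asymptotics of a two-component model to \cite{DMMY}. Kadar \cite{Kad} found weak null systems without global solutions, but his examples rely on undifferentiated unknowns. To our knowledge, no necessary and sufficient condition was known for \eqref{sys}, even in the semi-linear case.

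The sufficiency proof uses Alinhac's ghost weight \cite{Al10} and, as in \cite{HY}, a trace inequality. The new point is a matrix weight adapted to $B_\om$, which degenerates slowly in time and is built by averaging over shrinking caps of $S^2$. For the necessity, we realize solutions of \eqref{asy} by solving \eqref{sys} backward with a cutoff, an idea taken from scattering constructions such as \cite{LS}. We then send Gaussian beams \cite{Ra}, \cite{Sb} along rays that pass the origin at a large distance $\rho$. Nearly tangent rays were used by Anderson and Zbarsky \cite{AZ} to prove instability of plane waves. Our rays follow the curves $q=\rho^2/(2t)$, whereas for $A\equiv0$ the system \eqref{asy} sees only the lines of constant $q$. A beam can therefore stay on a narrow moving peak of $V$, and this forces \eqref{S}. If the two light cones differ, the components of the beam decouple at high frequency, and this forces \eqref{D}.

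Section 2 collects the basic tools. The two implications of Theorem \ref{main} are proved in Sections 3 and 4, and Theorem \ref{growth} in Section 5. The beams are constructed in the Appendix.

\section{Preliminaries}
We write $\jq=(1+q^2)^{1/2}$, $\kappa'=[\kappa/2]$, $\delta=1/100$, and
\[
g_i^{\alpha\beta}\p^2_{\alpha\beta}=\Box+h_i^{\alpha\beta}(\p u)\p^2_{\alpha\beta}.
\]
The good derivatives are $T_\alpha=\p_\alpha+\ho_\alpha\p_t$, so that $T_0=0$. We put
\[
|\p u|_k=\sum_{|a|\le k}|\p Z^au|,\qquad |Tu|_k=\sum_{|a|\le k}|TZ^au|.
\]
The Jacobian matrix of $B_\om$ is $B'_\om(V)$. We fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. The standard local theory for \eqref{sys} (existence, uniqueness, continuation and dependence on the data; see \cite{Ho}) is used without comment.

\begin{lemma}\label{sob}
For $k\le\kappa-3$ and $|a|\le\kappa-2$ we have
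\begin{gather*}
|\p u|_k\le C(1+t+r)^{-1}\jq^{-1/2}W_\kappa(u(t)),\qquad |Z^au|\le Cr^{-1/2}W_\kappa(u(t)),\\
|Tu|_k\le C(1+t+r)^{-3/2}W_\kappa(u(t)).
\end{gather*}
\end{lemma}
\begin{proof}
The first bound is the Klainerman--Sobolev inequality. The second follows from $r^{1/2}\|v(r\,\cdot)\|_{L^4(S^2)}\le C\|\nabla v\|_{L^2}$ and the embedding $W^{1,4}(S^2)\subset L^\infty(S^2)$; see \cite[Lemmas 2.4, 2.5]{HY}. For $r\ge\max(1,t/2)$, the third follows from the second and $|Tv|\le Cr^{-1}\sum_{|a|=1}|Z^av|$. Elsewhere it follows from the first.
\end{proof}

Next we commute \eqref{sys} with $Z^a$, where $|a|\le k\le\kappa-1$, assuming that $|\p u|_{\kappa'}$ is bounded. The expression $g_i^{\alpha\beta}\p^2_{\alpha\beta}Z^au_i$ is a sum of terms that are at least cubic, of bilinear forms in $(\p Z^bu_j,\p^2Z^cu_i)$ with $|c|<|a|$, and of bilinear forms in $(\p Z^bu_j,\p Z^cu_l)$. In both cases $|b|+|c|\le|a|$. A null form generates only null forms \cite[Lemma 2.1]{HY}. Substituting
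\begin{equation}\label{dec}
\p_\alpha=T_\alpha-\ho_\alpha\p_t,
\end{equation}
we find that the null forms and the higher-order terms are bounded by a constant times
\[
\mathcal N_k=|\p u|_{\kappa'}|Tu|_k+\bigl(|Tu|_{\kappa'}+|\p u|_{\kappa'}^2\bigr)|\p u|_k .
\]
If $A\equiv0$, the same substitution in the leading semi-linear terms gives
\begin{equation}\label{comm}
g_i^{\alpha\beta}\p^2_{\alpha\beta}Z^au_i=c_a\bigl(B'_\om(\p_tu)\p_tZ^au\bigr)_i
+O\Bigl(\mathcal N_k+{\sum}'|\p Z^bu||\p Z^cu|\Bigr).
\end{equation}
Here $c_0=1$, $c_a=2$ for $a\ne0$, and $\sum'$ runs over $|b|+|c|\le|a|$ with $|b|,|c|<|a|$.

In the region $D=\{t\ge1,\ r\ge t/2\}$ we use the coordinates $(s,q,\om)$. We call $V=r\p_tu$ the \emph{profile} of $u$, and we put $V^a=r\p_tZ^au$. The following equations are of the kind used in \cite{LR10} and \cite{KMS}.

\begin{lemma}\label{prof}
Suppose that $W_\kappa(u(t))\le\e(1+t)^\delta$ with $\e\le1$. Then $V$ satisfies \eqref{asy} in $D$ up to an error $O(\e t^{-1/3})$. If $A\equiv0$ and $1\le|a|\le\kappa'$, then also
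\begin{equation}\label{profa}
\p_sV^a=B'_\om(V)V^a+O\Bigl({\sum}'|V^b||V^c|+\e t^{-1/3}\Bigr).
\end{equation}
\end{lemma}
\begin{proof}
Let $L=\p_t+\p_r=(t+r)^{-1}(S+\sum\om_kL_k)$, so that $\p_s=tL$. For any $w$,
\[
2L(r\p_tw)=r\Box w+r^{-1}\Delta_{S^2}w+rL^2w+2Lw.
\]
The last three terms are $O(r^{-1}\sum_{1\le|b|\le2}|Z^bw|)$ in $D$. Lemma \ref{sob} therefore gives $\p_sV^a=\frac12tr\Box Z^au+O(\e t^{-1/3})$. We insert \eqref{sys} or \eqref{comm} and use \eqref{dec}. Every term with a good derivative, and every higher-order term, contributes $O(\e t^{-1/3})$. In the remaining terms we use
\[
r\p_t^2u=-\p_qV+O(\e t^{\delta-1/2}),\qquad t/r=1+O(|q|/t),
\]
together with $|V^b|+|\p_qV|\le C\e t^\delta\jq^{-1/2}$.
\end{proof}

We shall need an energy identity with a matrix weight. Let $\Pi$ be a symmetric $2\times2$ matrix, Lipschitz in $(t,x)$, which is diagonal unless $h_1\equiv h_2$. For $w=(w_1,w_2)$ put
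\[
J^\alpha_{ij}=g_i^{\alpha\beta}(\p_\beta w_i\,\p_tw_j+\p_\beta w_j\,\p_tw_i)-\delta_0^\alpha g_i^{\beta\gamma}\p_\beta w_i\,\p_\gamma w_j,
\]
and write $\Pi\cdot J^\alpha=\sum\Pi_{ij}J^\alpha_{ij}$. If $\Pi\ge0$, then $\Pi\cdot J^0$ is comparable to $\sum_\alpha\langle\Pi\p_\alpha w,\p_\alpha w\rangle$.

\begin{lemma}\label{energy}
Let $F_i=g_i^{\alpha\beta}\p^2_{\alpha\beta}w_i$. Then
\begin{equation}\label{id}
\frac d{dt}\int\Pi\cdot J^0dx=\int\bigl(\p_\alpha\Pi\cdot J^\alpha+2\langle\Pi\p_tw,F\rangle+\Pi\cdot J^*\bigr)dx,
\end{equation}
where $J^*_{ij}=(\p_\alpha h_i^{\alpha\beta})(\p_\beta w_i\p_tw_j+\p_\beta w_j\p_tw_i)-(\p_th_i^{\beta\gamma})\p_\beta w_i\p_\gamma w_j$. Both $J^*_{ij}$ and $\ho_\alpha J^\alpha_{ij}+\sum_kT_kw_i\,T_kw_j$ are bounded by
\begin{equation}\label{err}
C|\p u|_1|Tw||\p w|+C\bigl(|Tu|_1+|\p u|_1^2\bigr)|\p w|^2+C\sum_l|A_{il}|\,|\p u_l|_1|\p w_i||\p w_j|.
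\end{equation}
\end{lemma}
\begin{proof}
When $g_i=g_j$ we have $\p_\alpha J^\alpha_{ij}=F_i\p_tw_j+F_j\p_tw_i+J^*_{ij}$, which gives \eqref{id}. For $h_i=0$ we have $\ho_\alpha J^\alpha_{ij}=-\sum_kT_kw_iT_kw_j$. In the terms containing the linear part of $h_i$ we use \eqref{dec}. Those without a good derivative then carry a factor $A_{il}$.
\end{proof}

We now record some linear algebra. From here on, $\alpha$ and $\beta$ denote real numbers when they are not indices. Suppose that $B_\om(V)=\ell(V)MV$ with $|\ell|=1$. Then $|M|\le C$ uniformly in $\om$. Write $M=\alpha I+M_0$ with $\tr M_0=0$, and suppose that $\det M_0=\beta^2$ with $\beta\ge0$. Then $M_0$ is the product of a rotation through $\pi/2$ and a semidefinite symmetric matrix. Hence there are orthonormal coordinates $V=(X,Y)$ in which
\begin{equation}\label{nf}
M_0(X,Y)=m(-d^2Y,X),\qquad 0\le d\le1,\qquad\beta=|m|d.
\end{equation}
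We write $\ell(V)=\ell_XX+\ell_YY$. The solutions of $dv/d\sigma=B_\om(v)$ are given by
\begin{equation}\label{flow}
v=e^{\alpha\tau}\Bigl(\cos\beta\tau\,I+\frac{\sin\beta\tau}\beta M_0\Bigr)v(0),\qquad\frac{d\tau}{d\sigma}=\ell(v),\qquad\tau(0)=0,
\end{equation}
with the obvious meaning if $\beta=0$. Condition \eqref{S} is the same as $\alpha^2\le(4K-1)\det M_0$.

\begin{lemma}\label{semi}
Let $R$ and $\beta>0$ be semi-algebraic functions on a semi-algebraic set, with $R$ unbounded above. Then there are $N>0$ and a sequence of points along which $R\to\infty$ and $\beta\ge R^{-N}$.
\end{lemma}
\begin{proof}
By the Tarski--Seidenberg theorem, $n\mapsto\sup\{\min(\beta,1):R\ge n\}$ is a positive semi-algebraic function of the real variable $n$. It is therefore at least $2n^{-N}$ for some $N$ and all large $n$; see \cite[Chapter 2]{BCR}.
\end{proof}

\section{Proof of Theorem \ref{main}: sufficiency}
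Under (II) the solutions of \eqref{asy} may be unbounded. The next lemma provides norms in which the linearized vector field is nevertheless bounded.

\begin{lemma}\label{ode}
Assume {\rm (II)}. There are constants $C,K_1$ and symmetric matrices $0\le Q_\om\le I$, measurable in $\om$ and diagonal unless $h_1\equiv h_2$, with the following property. Put $|W|^2_{\om,\mu}=\langle Q_\om W,W\rangle+\mu^2|W|^2$. Suppose that $V'=B_\om(V)+f$ on $[s_0,s]\subset[0,\infty)$ and $|V(s_0)|+\int_{s_0}^s|f|\le\e$. Then $|V(s)|\le\e e^{K_1\e s}$, and
\begin{equation}\label{lin}
|B'_\om(V(s))W|_{\om,\mu}\le C\e|W|_{\om,\mu}\qquad\text{for }W\in\R^2,\ 0<\mu\le e^{-K_1\e s}.
\end{equation}
\end{lemma}
\begin{proof}
We use \eqref{nf}, with $|\alpha|\le K'\beta\le Cd$. If $m=0$, then $B_\om=0$ and we take $Q_\om=I$. Otherwise put $z=X+idY$. When $f=0$,
\[
z'=(\alpha+imd)\ell(V)z .
\]
We claim that $|z|\le C\e$ in general. If $d=0$, then $\alpha=0$ and $|z'|\le|f|$, so the claim is clear. If $d>0$, choose $\phi$ so that $m\ell(V)$ is a positive multiple of $\operatorname{Im}(e^{i\phi}z)$. Along the unperturbed flow, the angle $|\arg(e^{i\phi}z)|\in[0,\pi]$ increases at the rate $\beta|\ell(V)|$, while $(\log|z|)'=\alpha\ell(V)$. Hence
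\[
\mathcal L(z)=|z|\exp\bigl(-K'|\arg(e^{i\phi}z)|\bigr)
\]
does not increase along that flow. Since $\mathcal L$ is Lipschitz, with a constant depending only on $K'$, the perturbed solution satisfies $\mathcal L(z)'\le C|f|$ almost everywhere. This proves the claim.

It follows that
\[
|(MV)_X|\le Cd\e,\quad|(MV)_Y|\le C\e,\quad d|\ell(V)|\le C\e,\quad|\ell(V)|\le C\e+|\ell_Y||Y|.
\]
In particular $|V|'\le K_1\e|V|+|f|$, which gives the bound for $V$. Put $\Lambda=|m\ell_Y|$. Since $B'_\om(V)W=\ell(V)MW+\ell(W)MV$, in the coordinates $(X,Y)$ we have
\[
B'_\om(V)=\begin{pmatrix}O(\e)&O(d\e)\\O(\e+\Lambda|Y|)&O(\e)\end{pmatrix}.
\]
Let $\mu_0=\min(1,d/\Lambda)$, with $\mu_0=1$ if $\Lambda=0$. Then $d\le C\mu_0$ and $\mu_0\Lambda|Y|\le C\e$. Also $\mu|Y|\le\e$. So $B'_\om(V)$ has operator norm $O(\e)$ for the norm $(X^2+\max(\mu_0,\mu)^2Y^2)^{1/2}$. This is \eqref{lin} with $\langle Q_\om V,V\rangle=X^2+\mu_0^2Y^2$.

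Suppose now that \eqref{D} holds, and let $(e_1,e_2)$ be the unit vector of the $Y$-axis. Then
\[
|M_{11}-M_{22}|=2|m|(1-d^2)|e_1e_2|,\qquad|\ell M|\ge\Lambda-|\alpha|.
\]
Thus \eqref{D} gives $\Lambda(1-d^2)|e_1e_2|\le Cd$. Together with $d\le C\mu_0$, this yields $|e_1e_2|\le C\mu_0$. Say $|e_1|\le|e_2|$. Since $X=\pm(e_2V_1-e_1V_2)$, the form $X^2+\mu_0^2Y^2$ is uniformly comparable to $V_1^2+\mu_0^2V_2^2$, and we take the latter instead. All the choices can be made semi-algebraically, hence measurably, in $\om$.
\end{proof}

\begin{proposition}\label{apriori}
Assume {\rm (II)}. If $\e_1$ is small and a solution satisfies $W_\kappa(u(t))\le\e_1(1+t)^\delta$ on $[0,T)$, then
\[
W_\kappa(u(t))\le CW_\kappa(u(0))(1+t)^{C\e_1}\quad\text{on }[0,T),
\]
with $C$ independent of $\e_1$ and $T$.
\end{proposition}
\begin{proof}
The usual energy inequality covers $t\le1$, so let $t\ge1$.

\emph{Step 1: pointwise bounds.} Put $\varphi(q)=(1+\max(-q,0))^{-1/4}$. A line of constant $(q,\om)$ enters $D$ at $t=\max(1,-2q)$. By Lemmas \ref{sob} and \ref{prof}, the value of $V$ at that point and the integral of the error along the line are both $O(\e_1\varphi(q))$. Lemma \ref{ode} gives, in $D$,
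\begin{equation}\label{pt0}
|V|\le C\e_1\varphi(q)t^{C\e_1},\qquad|B'_\om(V)W|_{\om,\mu}\le C\e_1|W|_{\om,\mu},
\end{equation}
where $\mu=\mu(t)=t^{-K_2\e_1}$ and $K_2$ is a large constant. We claim that
\begin{equation}\label{pt1}
|V^a|\le C\e_1t^{C\e_1}\quad\text{in }D,\qquad|a|\le\kappa'.
\end{equation}
If this holds for lower orders, then \eqref{profa}, \eqref{pt0} and the monotonicity of $\mu$ give
\[
\p_s|V^a|_{\om,\mu}\le C\e_1|V^a|_{\om,\mu}+C\e_1^2e^{C\e_1s}+C\e_1e^{-s/3}.
\]
The initial value is $O(\e_1)$, so \eqref{pt1} follows by induction. Using \eqref{dec} in $D$ and Lemma \ref{sob}, we obtain, for all $x$,
\begin{equation}\label{pt2}
|\p u|_{\kappa'}\le C\e_1t^{-1+C\e_1}.
\end{equation}

\emph{Step 2: the weight.} For a large constant $K_3$ define
\[
P(t,\om)=\frac1{8\pi}\int_{S^2}\bigl(1-t^{K_3\e_1}|\om-\om'|\bigr)_+\bigl(Q_{\om'}+\mu(t)^2I\bigr)d\om'.
\]
The kernel is not normalized, so that it decreases in $t$. We have
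\begin{equation}\label{P}
ct^{-C\e_1}I\le P\le I,\qquad\p_tP\le0,\qquad|\nabla_\om P|\le C.
\end{equation}
By \eqref{pt1}, the matrix $B'_\om(V(s,q,\om))$ is Lipschitz in $\om$ with a constant $C\e_1t^{C\e_1}$ independent of $K_3$. For $K_3$ large, it therefore varies by at most $C\e_1\mu$ on the support of the kernel. So the second inequality in \eqref{pt0} remains true there with the norm $|\cdot|_{\om',\mu}$. Integration in $\om'$ gives
\begin{equation}\label{PB}
|\langle PW,B'_\om(V)W\rangle|\le C\e_1\langle PW,W\rangle\quad\text{in }D.
\end{equation}

Let $\eta=1/20$ and $\psi(q)=\int_0^q\langle q'\rangle^{-1-2\eta}dq'$. Put $\zeta=1-\chi(4r/t-1)$ and $\chi_*=\chi(q/\sqrt t)$. With $\nu=K_4\e_1$, where $K_4$ is chosen below, set
\[
\Pi=e^{\psi(q)}\Bigl\{\varphi(q)\zeta\bigl[\chi_*P+(1-\chi_*)I\bigr]+t^{-\nu}I\Bigr\}.
\]
This matrix is diagonal unless $h_1\equiv h_2$, and $ct^{-\nu}I\le\Pi\le CI$. Regard it as a function of $(t,q,\om)$. By \eqref{P}, the square bracket is nondecreasing in $q$ and nonincreasing in $t$. The functions $\varphi$ and $\zeta$ are nondecreasing in $q$, and $\varphi\le Ct^{-1/4}$ where $0<\zeta<1$. Hence
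\begin{equation}\label{Pi}
\begin{gathered}
ct^{-\nu}\jq^{-1-2\eta}I\le\Pi_q\le CI,\qquad\Pi_t\le Ct^{-5/4}I,\\
r^{-1}|\nabla_\om\Pi|\le Ct^{-1}\varphi\zeta\chi_*\le Ct^{-2/3}\jq^{-1/2-\eta}.
\end{gathered}
\end{equation}
For the last inequality we used that $-t/2\le q\le2\sqrt t$ on the support of $\zeta\chi_*$.

\emph{Step 3: the energy.} For $0\le k\le\kappa-1$, let $E_k$ be the sum of $\int\Pi\cdot J^0dx$ over $w=Z^au$, $|a|\le k$. Then $ct^{-\nu}W_{k+1}^2\le E_k\le CW_{k+1}^2$. Put
\[
\mathcal R_k=t^{-2/3}\jq^{-1/2-\eta}|Tu|_k|\p u|_k+t^{-9/8}|\p u|_k^2 .
\]
By Lemma \ref{sob}, both $\mathcal N_k|\p u|_k$ and \eqref{err} are $O(\mathcal R_k)$. We decompose
\[
\p_\alpha\Pi\cdot J^\alpha=\Pi_t\cdot J^0+\Pi_q\cdot\ho_\alpha J^\alpha+r^{-1}\sum_{j=1}^3(\nabla_\om\Pi)_j\cdot J^j.
\]
The components of $J$ tangent to the spheres are $O(|Tw||\p w|+|\p u||\p w|^2)$. So \eqref{Pi} and Lemma \ref{energy} give
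\[
\p_\alpha\Pi\cdot J^\alpha+\Pi\cdot J^*\le-ct^{-\nu}\jq^{-1-2\eta}|Tw|^2+C\mathcal R_k.
\]

Consider next the main term of \eqref{comm}. If $r\le3t/4$ or $q\ge\sqrt t$, then $|\p_tu|\le Ct^{-5/4+\delta}$, and its contribution is $O(\mathcal R_k)$. Elsewhere $\Pi=e^\psi(\varphi P+t^{-\nu}I)$ and $\p_tu=V/r$. By \eqref{pt0} and \eqref{P}, we can fix $K_4$ so large that $t^{-\nu}|V|I\le C\e_1\varphi P$. Together with \eqref{PB}, this gives
\[
|\langle\Pi\p_tw,B'_\om(\p_tu)\p_tw\rangle|\le C\e_1t^{-1}\langle\Pi\p_tw,\p_tw\rangle+C\mathcal R_k
\]
everywhere. By \eqref{pt2}, the sum $\sum'$ in \eqref{comm} is at most $C\e_1t^{-1+C\e_1}|\p u|_{k-1}$. Finally, Young's inequality bounds $C\mathcal R_k$ by half of the sum of the negative terms plus $C(t^{\nu-4/3}+t^{-9/8})|\p u|_k^2$. For small $\e_1$ we arrive at
\[
E_k'\le C\bigl(\e_1t^{-1}+t^{-17/16}\bigr)E_k+C\e_1t^{-1+C\e_1}E_{k-1}^{1/2}E_k^{1/2},\qquad E_{-1}=0.
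\]
Gronwall's inequality and induction on $k$ give $E_k^{1/2}\le CW_\kappa(u(0))t^{C\e_1}$.
\end{proof}

Given $W_\kappa(u(0))\le\e$, take for $\e_1$ a large multiple of $\e$. For small $\e$, the conclusion of Proposition \ref{apriori} improves its hypothesis. The continuity argument then proves global stability under (II).

It remains to treat (I), where the argument is a version of that in \cite{HY}. Write $N_i=W_\kappa(u_i(t))$ and suppose that
\[
N_1+(1+t)^{-\nu}N_2\le\e_1,\qquad\nu=K_5\e_1.
\]
We apply Lemma \ref{energy} with $\Pi=e^{\psi}\operatorname{diag}(1,t^{-2\nu})$. The resulting energy $E=E_{\kappa-1}$ is comparable to $N_1^2+t^{-2\nu}N_2^2$. The null forms and the higher-order terms contribute $O(\mathcal R_{\kappa-1})$ and are absorbed as above. By \eqref{HY}, every other term comes from the second equation and contains a factor $u_1$. This includes the last term of \eqref{err}. By Lemma \ref{sob}, these terms contribute at most
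\[
Ct^{-1-2\nu}(N_1N_2^2+N_1^2N_2)\le C\e_1t^{-1-2\nu}(N_1^2+N_2^2).
\]
For $K_5$ large, the part with $N_2^2$ is absorbed by $\int\Pi_t\cdot J^0dx\le-c\nu t^{-1-2\nu}N_2^2$. Hence $E'\le C(\e_1t^{-1-2\nu}+t^{-17/16})E$. The integral of this coefficient over $[1,\infty)$ is bounded independently of $\e_1$. So $N_1+(1+t)^{-\nu}N_2\le CW_\kappa(u(0))$, and the continuity argument again gives \eqref{stable}.

\section{Proof of Theorem \ref{main}: necessity}
We first construct solutions with a prescribed profile. Let $\mathcal F$ be the set of $f\in C_0^\infty((-5,5);\R^2)$ with $\int f=0$. Let $\Phi_s$ be the flow of $B_\om$. Note that $\Phi_s(cV)=c\Phi_{cs}(V)$. For small $\e$ we put
\[
s_1=\e^{-1/2},\qquad t_1=e^{s_1},\qquad s_2=s_1+\int_0^{\log2}\chi(e^s)ds.
\]

\begin{lemma}\label{real}
Suppose that \eqref{sys} is globally stable. Let $f\in\mathcal F$, and let $\e$ be small in terms of $\|f\|_{C^\kappa}$. Then there is a global solution with
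\begin{equation}\label{bg}
W_\kappa(u(t))\le C_0\e(1+t)^{C_0\e}
\end{equation}
and $V(s_1,q,\om)=\e f(q)+O(\e^2)$. The constants depend only on a bound for $\|f\|_{C^\kappa}$. Moreover:

{\rm (a)} For each $\om$, the system \eqref{asy} has a $C^2$ solution $v(\sigma,q)$ on $[0,\infty)\times\R$ with $v(0,\cdot)=f$ and $|v|+|\p_qv|\le Ce^{C\sigma}$.

{\rm (b)} If $A\equiv0$, $q\ge-1$, $s_2\le s\le\e^{-2}$ and $\int_0^{s-s_2}|\Phi_{s'}(\e f(q))|ds'\le\e^{-1/4}$, then
\[
|V(s,q,\om)-\Phi_{s-s_2}(\e f(q))|\le e^{-s_1/4}.
\]
\end{lemma}
\begin{proof}
Let $F$ be the compactly supported primitive of $-f$. For $t>5$ the function $\e F(r-t)/r$ is a free wave, with $W_\kappa\le C\e$ and with profile $\e f(q)$. Multiply the nonlinear terms of \eqref{sys} by $\chi(t/t_1)$, and let $\bar u$ be the solution of the modified system that equals this free wave for $t\ge2t_1$.

For $0\le t\le2t_1$ this solution is supported in $r\le Ct_1$, where all the functions $Z^a\chi(t/t_1)$ are bounded. The usual energy inequality and Lemma \ref{sob} give
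\[
W_\kappa(\bar u(t))\le C\e\exp\Bigl(C\int_t^{2t_1}\frac{W_\kappa(\bar u(t'))}{1+t'}dt'\Bigr).
\]
Since $\e\log t_1\to0$, the solution extends back to $t=0$ with $W_\kappa(\bar u(t))\le C\e$. Let $u$ be the solution of \eqref{sys} with the same data at $t=0$. By stability it is global and satisfies \eqref{bg}. It equals $\bar u$ for $t\le t_1$. Lemma \ref{prof} holds for $\bar u$, with the quadratic terms multiplied by $\chi(t/t_1)$. Integrating over $t_1\le t\le2t_1$, we get $V(s_1)=\e f+O(\e^2)$.

(a) Put $v_\e(\sigma,q)=\e^{-1}V(s_1+\sigma/\e,q,\om)$. By \eqref{bg} and Lemma \ref{sob}, $|\p_q^kv_\e|\le Ce^{C\sigma}$ for $k\le4$. Moreover, $v_\e$ solves \eqref{asy} up to an error $O(\e^{-1}e^{-s_1/3})$. The Arzel\`a--Ascoli theorem gives a limit $v$ as $\e\to0$ along a sequence.

(b) For $A\equiv0$ the cutoff is just a change of the time variable. Hence $V(s_1)=\Phi_{s_1-s_2}(\e f)+O(e^{-s_1/3})$. As long as the difference in (b) is at most $e^{-s_1/4}$, Gronwall's inequality bounds it by
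\[
Ce^{-s_1/3}\exp\bigl(C\e^{-1/4}+C\e^{-2}e^{-s_1/4}\bigr),
\]
which is less than $\frac12e^{-s_1/4}$. The assertion follows by continuity.
\end{proof}

The case of quasi-linear terms that violate the null condition is settled by part (a) alone.

\begin{proposition}\label{quasi}
Suppose that $A\not\equiv0$ and that the conclusion of Lemma {\rm\ref{real}(a)} holds for every $f\in\mathcal F$. Then {\rm (I)} holds.
\end{proposition}
\begin{proof}
Note that $f$ may be prescribed freely near $q=0$. If $f(0)=0$, then $v(\sigma,0)=0$ for all $\sigma$, and $w=\p_qv(\sigma,0)$ solves $w_i'=-w_i\sum_jA_{ij}w_j$. If $A_{ii}\ne0$, this system has a solution on the $i$-th axis that blows up. So $A_{11}=A_{22}=0$. If $A_{12}A_{21}\ne0$, it has the solution $-(1-\sigma)^{-1}(1/A_{21},1/A_{12})$. So $A_{12}A_{21}=0$ for all $\om$. By analyticity in $\om$, we may assume that $A_{12}\equiv0$ and $A_{21}\not\equiv0$.

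It is enough to prove the rest of \eqref{HY} on the dense set where $A_{21}\ne0$. After rescaling $v_1$, the system is
\begin{align*}
\p_\sigma v_1&=B_1=c_1v_1^2+c_2v_1v_2+c_3v_2^2,\\
\p_\sigma v_2+v_1\p_qv_2&=B_2=c_4v_1^2+c_5v_1v_2+c_6v_2^2.
\end{align*}
We must show that $c_1=c_2=c_3=c_6=0$.

Suppose that $c_3\ne0$. Replacing $(v_1,q)$ by $(-v_1,-q)$ if necessary, we may assume $c_3>0$. Fix $f$ with $f(q)=(-q,-q)$ near $0$. For small $\eta>0$ put $\sigma_0=\eta^{-1/2}$, and let $q(\sigma)$ solve $\dot q=v_1$, $q(0)=-\eta$. Since $v(\sigma,0)=0$, we have $q(\sigma)<0$. We claim that
\begin{equation}\label{wedge}
|v_1|,\,|v_2|\le2\eta,\quad v_1\ge|q|/2\qquad\text{for }q(\sigma)\le q\le0,\ 0\le\sigma\le\sigma_0.
\end{equation}
Indeed, as long as \eqref{wedge} holds, $q(\sigma)$ increases, so both backward characteristics through a point of this region stay in it. Integration along them gives $|v_i|\le\eta+C\eta^{3/2}$. Also $\p_\sigma v_1\ge-C\eta v_1$, so $v_1\ge|q|e^{-C\sqrt\eta}$. These bounds improve \eqref{wedge}, and the claim follows.

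On the curve $q(\sigma)$ we now have $|q(\sigma)|\le\eta e^{-\sigma/2}$ and $v_2\ge\eta/2$. Along it, $y=\p_\sigma v_2$ satisfies $y(0)=\eta+O(\eta^2)$ and
\[
\dot y=\frac{B_1}{v_1}(y-B_2)+B_1\p_{v_1}B_2+y\,\p_{v_2}B_2.
\]
While $y\ge\eta/4$, this gives $\dot y\ge\bigl(c_3\eta^2/(8v_1)-C\eta\bigr)y$. Hence $y\ge\eta/2$ up to time $\sigma_0$. By the Cauchy--Schwarz inequality,
\[
\int_{\sigma_0-1}^{\sigma_0}\frac{d\sigma}{v_1}\ge\Bigl(\int_{\sigma_0-1}^{\sigma_0}\dot q\,d\sigma\Bigr)^{-1}\ge\eta^{-1}e^{(\sigma_0-1)/2}.
\]
Thus $y(\sigma_0)\ge\frac12\sigma_0^{-2}\exp(c\sigma_0^{-2}e^{\sigma_0/2})$. As $\eta\to0$ this contradicts $|y|\le Ce^{C\sigma}$. So $c_3=0$.

Now take $f(0)=(0,y_0)$. Then $v_1(\sigma,0)=0$ and $\p_\sigma v_2=c_6v_2^2$ at $q=0$. This forces $c_6=0$, so $v_2(\sigma,0)=y_0$. The vector $w=\p_qv(\sigma,0)$ solves
\[
w_1'=c_2y_0w_1,\qquad w_2'=-w_1(w_2-c_5y_0).
\]
If $c_2\ne0$, the choice $c_2y_0=1$, $w_1(0)=-1$, $w_2(0)\ne c_5y_0$ gives doubly exponential growth. So $c_2=0$. Finally, $\p_\sigma v_1=c_1v_1^2$ forces $c_1=0$.
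\end{proof}

The weak null condition implies the hypothesis of Proposition \ref{quasi}. Conversely, (I) implies the weak null condition, as observed in \cite{HY}. This completes the proof of Theorem \ref{main} for $A\not\equiv0$, including its last assertion.

For $A\equiv0$ we need more information than \eqref{asy} provides. It comes from the following result, which does not assume stability and is proved in the Appendix.

\begin{proposition}\label{ray}
Let $A\equiv0$ and $C_0\ge1$. There is $C_1$ such that the following holds for small $\e$. Let $u$ be a solution on $[0,T]$ satisfying \eqref{bg}, let $\om_0\in S^2$, and suppose that
\begin{equation}\label{range}
\rho\ge1/\e,\qquad T\ge\rho^2/2,\qquad T^{C_0\e}\le\rho^{1/100}.
\end{equation}
Define the matrix
\[
\mathcal I=\int_{\rho^{7/4}}^TB'_{\om_0}\Bigl(V\Bigl(\log t,\frac{\rho^2}{2t},\om_0\Bigr)\Bigr)\frac{dt}t.
\]
Put $\Gamma=\frac12\tr\mathcal I$ if $h_1\equiv h_2$, and $\Gamma=\max(\mathcal I_{11},\mathcal I_{22})$ otherwise. Then there is a solution $\tilde u$ on $[0,T]$ with
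\[
W_\kappa(\tilde u(0))\le C_1\e,\qquad W_\kappa(\tilde u(T))\ge C_1^{-1}\e e^\Gamma.
\]
\end{proposition}

Assume from now on that $A\equiv0$ and that \eqref{sys} is globally stable. Applying \eqref{stable} to $\tilde u$, we find that the solutions of Lemma \ref{real} satisfy
\begin{equation}\label{key}
\tfrac12\tr\mathcal I\le\Gamma\le C(1+\e\log T).
\end{equation}
The constant is uniform in $\om_0$, in $(\rho,T)$ subject to \eqref{range}, and in $f$ bounded in $C^\kappa$. The part of $\mathcal I$ with $t\le2t_1$ is $O(\sqrt\e)$. We derive (II) in three steps.

\emph{Step 1: factorization.} By Lemma \ref{real}(a), no trajectory of $B_\om$ blows up. Complete quadratic vector fields in the plane were classified in \cite{BM}; we give the short argument for the part we need. If $B_\om(e)$ is parallel to $e\ne0$, then $B_\om(e)=0$, since otherwise a trajectory on $\R e$ blows up. Such a vector $e$ exists, because $\det(V,B_\om(V))$ is a cubic form. The two components of $B_\om$ thus have a common linear factor, and $B_\om(V)=\ell(V)MV$ with $|\ell|=1$.

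Suppose that $M$ has a nonzero real eigenvalue, with eigenvector $e$. Then $\ell(e)=0$, so $\ell M=c\ell$ for some $c$. Since $\ell(v)'=c\,\ell(v)^2$, we have $c=0$. Hence $MV=n(V)e$ for a linear form $n$, and $B_\om(V)=n(V)\ell(V)e$. The map $V\mapsto\ell(V)e$ is nilpotent. Therefore we can always choose the factorization so that either $M$ is nilpotent, or $M$ has eigenvalues $\alpha\pm i\beta$ with $\beta>0$. Let $\Sigma$ be the semi-algebraic set of all triples $(\om,\ell,M)$ of the second kind.

\emph{Step 2: proof of \eqref{S}.} We must show that $R=|\alpha|/\beta$ is bounded on $\Sigma$. If it is not, Lemma \ref{semi} gives a sequence with $R\to\infty$ and $\beta\ge R^{-N}$. Changing the signs of $\ell$ and $M$, we may assume $\alpha>0$.

In the coordinates \eqref{nf}, let $v(\sigma)$ be the trajectory with $v(0)=(d^2\ell_X,\ell_Y)$. Then $|v(0)|\le1$ and $\ell M_0v(0)=0$. Also $y_0:=\ell(v(0))\ge d^2\ge c\beta^2$. By \eqref{flow},
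\[
\ell(v)=y_0e^{\alpha\tau}\cos\beta\tau,\qquad|v|\le e^{\alpha\tau}(1+C\tau).
\]
Let $\sigma_*$ be the time at which $\tau=1/\beta$. Since $d\sigma=d\tau/\ell(v)$, we have
\begin{equation}\label{times}
\sigma_*\le C\beta^{-3},\qquad\int_0^{\sigma_*}|v|d\sigma\le C\beta^{-4}.
\end{equation}
Also $\sigma_*\ge c$, because $|v(\sigma_*)|\to\infty$. On $[0,\sigma_*]$, and for large $R$,
\begin{equation}\label{trace}
\tr B'_\om(v)=\ell(Mv)+2\alpha\ell(v)=y_0e^{\alpha\tau}(3\alpha\cos\beta\tau-\beta\sin\beta\tau)\ge c\beta^3e^{\alpha\tau}.
\end{equation}

We now choose a profile whose peak travels along the ray. Put $\e=e^{-R/2}$. Fix $\zeta_0\in C_0^\infty((1/2,3))$ with $0\le\zeta_0\le1$ and $\zeta_0=1$ on $[1,2]$. Take $f\in\mathcal F$, bounded in $C^\kappa$ along the sequence, with
\[
f(q)=\zeta_0(q)v(\e\log q)\qquad\text{for }q>0.
\]
Define $T$ and $\rho$ by $\log T=s_2+\sigma_*/\e$ and $\rho^2=2T$. Then \eqref{range} holds and $\log T\le\e^{-2}$. On the curve $q=\rho^2/(2t)=T/t$ we have $\e(s-s_2)=\sigma_*-\e\log q$. So for $1\le q\le3$,
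\[
\Phi_{s-s_2}(\e f(q))=\e\zeta_0\,v\bigl(\zeta_0\sigma_*+(1-\zeta_0)\e\log q\bigr),
\]
while for $q\ge3$ the left-hand side vanishes. The argument of $v$ lies in $[0,\sigma_*]$, and it equals $\sigma_*$ for $T/2\le t\le T$. By \eqref{times}, Lemma \ref{real}(b) applies on the part $t\ge2t_1$ of the curve. Hence \eqref{trace} gives, with $\om_0=\om$,
\[
\tr\mathcal I\ge c\e\beta^3e^R-o(1)=c\beta^3e^{R/2}-o(1).
\]
By \eqref{key} and \eqref{times}, this is at most $C\beta^{-3}$. So $e^{R/2}\le CR^{6N}$, which is absurd. This proves \eqref{S}.

\emph{Step 3: proof of \eqref{D}.} Let $h_1\not\equiv h_2$. Fix $\om$, a unit vector $v_0$ and $\sigma>0$, and let $v$ be the trajectory starting at $v_0$. Take $f=v_0$ on $[-1,1]$, $\rho=1/\e$ and $\log T=s_2+\sigma/\e$. Then \eqref{range} holds for small $\e$. Letting $\e\to0$ in \eqref{key} and using Lemma \ref{real}(b), we obtain
\begin{equation}\label{diag}
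\int_0^\sigma B'_\om(v)_{ii}\,d\sigma'\le C(1+\sigma),\qquad i=1,2,
\end{equation}
with $C$ independent of $\om$, $v_0$ and $\sigma$.

We use \eqref{flow} in the range $\beta|\tau|\le1$. There $|\alpha\tau|\le C$ by Step 2, and $|Mv|\le C$ because $MM_0=\alpha M_0-\beta^2I$. The left-hand side of \eqref{diag} is therefore $\tau M_{ii}+O(\sigma)$. Since $M_{11}+M_{22}=2\alpha$, we get
\[
|\tau|\,|M_{11}-M_{22}|\le C(1+\sigma).
\]
Let $\gamma=|\ell M_0|$, and suppose that $\gamma>0$. Choose $v_0$ with $|\ell(v_0)|\ge1/2$ and $\ell M_0v_0\ge\gamma/2$. Then $\tau$ has the sign of $\ell(v_0)$, so the two terms of $\ell(v)$ in \eqref{flow} have the same sign. Thus $|\ell(v)|\ge c(1+\gamma|\tau|)$. Every value of $|\tau|$ with $\beta|\tau|\le1$ is therefore reached, at a time $\sigma\le C\gamma^{-1}\log(1+\gamma|\tau|)$. It follows that
\[
\gamma|\tau|\,|M_{11}-M_{22}|\le C\bigl(1+\log(1+|\tau|)\bigr)\qquad\text{whenever }\beta|\tau|\le1,
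\]
and this is trivially true for $\gamma=0$ as well.

If $\beta=0$, we let $|\tau|\to\infty$ and obtain $\gamma|M_{11}-M_{22}|=0$. If $\beta>0$, then $R=\gamma|M_{11}-M_{22}|/\beta$ satisfies $R\le C\log(2+1/\beta)$. By Lemma \ref{semi}, $R$ is bounded on $\Sigma$. Since $|\ell M|\le\gamma+C\beta$ and $\beta\le\sqrt{\det M}$, we obtain \eqref{D}. This finishes the proof of Theorem \ref{main}.

\section{Proof of Theorem \ref{growth}}
For \eqref{ex3} we have $A\equiv0$ and $B_\om(V)=V_2MV$ with $M=\left(\begin{smallmatrix}1&-1\\1&-1\end{smallmatrix}\right)$. The asymptotic system is
\[
\p_s(V_1-V_2)=0,\qquad\p_sV_2=(V_1-V_2)V_2,
\]
so the weak null condition holds. As $M$ is nilpotent, the semi-linear system obtained by deleting the null form satisfies (II) and is globally stable.

Apply Lemma \ref{real} to this semi-linear system, with $f=(2,1)$ on $[-1,1]$. The construction is invariant under rotations, so the solution $u$ is radial. The deleted null form vanishes on radial functions. Hence $u$ is also a global solution of \eqref{ex3}, and it satisfies \eqref{bg}, where we may assume $C_0\ge1$.

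For $|q|\le1$ and $s\ge s_1$, Lemma \ref{prof} gives $V_1-V_2=\e+O(\e^2)$. It then gives $\p_sV_2\ge\e V_2/2$ as long as $V_2\ge\e/2$. Since $V_2(s_1)=\e+O(\e^2)$, we conclude that
\[
B'_\om(V)_{11}=V_2\ge\tfrac14\e t^{\e/2}\qquad\text{for }|q|\le1,\ t\ge t_1.
\]
Now apply Proposition \ref{ray} to \eqref{ex3}, for which $h_1\not\equiv h_2$. Take $\rho=T^{1/(8C_0)}$. For small $\e$ and large $T$, condition \eqref{range} holds and $\rho^2\ge t_1$. The part of $\mathcal I_{11}$ with $t\le\rho^2$ is $O(\rho^{2C_0\e})=O(T^{\e/4})$. Thus
\[
\Gamma\ge\mathcal I_{11}\ge\tfrac12T^{\e/2}-CT^{\e/4}.
\]
The solution $\tilde u$ has the required properties, after $C_1\e$ is renamed $\e$. \qed

\begin{remark}\label{remex}
We verify the exponential bound stated for \eqref{ex2}. Here $2\alpha=\om_1$ and $2\beta=1-\om_3\ge\om_1^2/2$. Let $|v(0)|\le1$. Since $|\ell M_0|=2\beta^2$, formula \eqref{flow} gives $|\ell(v)|\le Ce^{\alpha\tau}$. Hence $|\alpha\tau|\le1$ as long as $|\alpha|\sigma\le c$. Moreover $\ell(v)$ never changes sign, so $\beta|\tau|\le\pi$ at all times. For $|\alpha|\sigma\ge c$ this gives $|\alpha\tau|\le\pi/|\alpha|\le C\sigma$. Therefore $e^{\alpha\tau}$, $|\tau|$ and $|v|$ are all bounded by $Ce^{C\sigma}$, uniformly in $\om$.
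\end{remark}

\appendix
\section{Proof of Proposition \ref{ray}}
If $h_1\not\equiv h_2$, we may assume by symmetry that $\Gamma=\mathcal I_{11}$. In both cases we work with the rays of $g_1$. For $\xi\in\R^3\setminus\{0\}$, let $\tau(t,x,\xi)>0$ be determined by $g_1^{\alpha\beta}\xi_\alpha\xi_\beta=0$, where $\xi_0=-\tau$. A ray is a solution of $\dot x=\p_\xi\tau$, $\dot\xi=-\p_x\tau$. Fix a unit vector $\om_\perp$ orthogonal to $\om_0$. We shall use a ray whose initial point lies within distance $\rho^{-2}$ of $(\rho\om_\perp,\om_0)$.

\emph{Step 1: separating the two cones.} Suppose that $h_1\not\equiv h_2$. We show that, after an arbitrarily small smooth change of $u$, the ray can be chosen so that
\begin{equation}\label{sep}
\mathcal D(t):=g_2^{\alpha\beta}\xi_\alpha\xi_\beta\ne0\quad\text{along the ray, for almost every }t\in[0,T].
\end{equation}
Such a change preserves \eqref{bg} up to a factor $2$ and alters $\mathcal I$ by at most $1$.

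Let $\mathcal K\subset[0,T]\times\R^3$ be a compact cylinder containing all the rays in question. At any point of $\mathcal K$, the gradient of a compactly supported solution of the linearized system can be prescribed freely. By compactness, there are finitely many such solutions $w^1,\dots,w^n$ whose gradients span $\R^8$ at each point of $\mathcal K$. For small $\mu\in\R^n$, let $u^\mu$ solve \eqref{sys} with the initial data of $u+\sum\mu_kw^k$. Then $\mu\mapsto\p u^\mu(t,x)$ is a submersion for each $(t,x)\in\mathcal K$.

By analyticity, the set where $h_1=h_2$ has measure zero in $\mathcal U$. By Fubini's theorem, for almost every small $\mu$ we have $h_1(\p u^\mu)\ne h_2(\p u^\mu)$ almost everywhere in $\mathcal K$. At such a point $g_2$ is not a multiple of $g_1$, because $g_1^{00}=g_2^{00}=1$. So almost no null direction of $g_1$ is null for $g_2$. The flow of the rays is a diffeomorphism at each time. A second use of Fubini's theorem thus gives \eqref{sep} for almost every initial point.

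\emph{Step 2: the ray.} By \eqref{bg}, \eqref{range} and Lemma \ref{sob},
\begin{equation}\label{decay}
|\p u|_1\le\frac{C\e\rho^{1/100}}{(1+t+r)\jq^{1/2}},\qquad|Tu|_1\le\frac{C\e\rho^{1/100}}{(1+t+r)^{3/2}},\qquad\e\log T\le\log\rho.
\end{equation}
Along the ray put $\theta=\xi/|\xi|$, $\widehat\theta=(-1,\theta)$, and
\[
\mathcal E=|\theta-\om|\,|\p u|_1+|Tu|_1+|\p u|_1^2.
\]
The quotient $\tau/|\xi|$ is a smooth function of $(\p u,\theta)$, with the expansion
\[
\frac\tau{|\xi|}=1-\frac12\sum_jG_1^{j,\alpha\beta\gamma}\widehat\theta_\alpha\widehat\theta_\beta\p_\gamma u_j+O(|\p u|^2).
\]
Since $A\equiv0$, \eqref{dec} shows that $\tau-|\xi|$, $\p_x\tau$ and $S\tau$ are $O(\mathcal E|\xi|)$. Here $S$ acts in $(t,x)$. Hamilton's equations and the homogeneity of $\tau$ give
\begin{equation}\label{ham}
\dot\xi=O(\mathcal E|\xi|),\qquad\frac d{dt}(x\cdot\xi-t\tau)=-S\tau=O(\mathcal E|\xi|),\qquad\frac d{dt}(x\wedge\xi)=O(|\p u|_1|\xi|).
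\end{equation}
We claim that, on $[0,T]$,
\begin{equation}\label{boot}
|\xi-\om_0|\le\rho^{-1/3},\qquad|x\cdot\theta-t|\le\rho^{-1/3},\qquad\bigl||x\wedge\theta|-\rho\bigr|\le\rho^{2/3}.
\end{equation}
As long as this holds, $r$ is comparable to $t+\rho$ and $|\theta-\om|\le C\rho/(t+\rho)$. From $r^2=(x\cdot\theta)^2+|x\wedge\theta|^2$ we also get
\begin{equation}\label{qray}
q=\frac{\rho^2}{r+t}\bigl(1+O(\rho^{-1/3})\bigr)+O(\rho^{-1/3}),\qquad\jq\ge\frac{c\rho^2}{t+\rho}.
\end{equation}
Then \eqref{decay} gives $\mathcal E\le C\rho^{1/100}(t+\rho)^{-3/2}$, and so
\begin{equation}\label{intE}
t\,\mathcal E+\int_0^t\mathcal E\,dt'\le C\rho^{-49/100},\qquad\int_0^t|\p u|_1dt'\le C\rho^{1/100}\log\rho.
\end{equation}
Integrating \eqref{ham} improves all three bounds in \eqref{boot}, since $\rho\ge1/\e$ is large. The claim follows.

By \eqref{qray}, the integral of $|\p u|$ along the ray over $t\le\rho^{7/4}$ is $O(\rho^{1/100-1/8})$. For $t\ge\rho^{7/4}$ we have
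\[
q=\rho^2/(2t)+O(\rho^{-1/12}),\qquad\om=\om_0+O(\rho^{-1/3}),\qquad r/t=1+O(\rho^{-1/3}).
\]
The profile and its first derivatives in $(q,\om)$ are $O(\e\rho^{1/100})$. Hence
\begin{equation}\label{compare}
\int_0^TB'_\om(\p_tu)\big|_{x=x(t)}\,dt=\mathcal I+O(1).
\end{equation}

\emph{Step 3: the beam.} From now on $u$, $T$ and the ray are fixed, and $\lambda\to\infty$. The implied constants in estimates involving $\lambda$ may depend on them. The constants $c$ and $C$ do not.

We use the Gaussian beam construction \cite{Ra}, \cite{Sb}. It provides smooth complex functions $\phi$ and $a_0$, with $a_0$ supported near the curve $(t,x(t))$, $0\le t\le T$, and with the following properties. On the curve, $\phi$ is real, $\p\phi=(\xi_0,\xi)$ and $a_0\ne0$. Near it, with $\varrho=|x-x(t)|$,
\[
\operatorname{Im}\phi\gtrsim\varrho^2,\qquad g_1^{\alpha\beta}\p_\alpha\phi\p_\beta\phi=O(\varrho^3),\qquad g_1^{\alpha\beta}(2\p_\alpha\phi\p_\beta a_0+a_0\p^2_{\alpha\beta}\phi)=O(\varrho).
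\]
Put $\Psi=\lambda^{3/4}a_0e^{i\lambda\phi}$. Then $\|\Psi(t)\|_{L^2}$ tends to a positive limit $n(t)$, and we normalize so that $n(0)=1$. Uniformly in $t$,
\[
\|\varrho^k\Psi\|_{L^2}=O(\lambda^{-k/2}),\qquad\|\p_\alpha\Psi-i\lambda\xi_\alpha(t)\Psi\|_{L^2}+\|g_1^{\alpha\beta}\p^2_{\alpha\beta}\Psi\|_{L^2}=O(\lambda^{1/2}).
\]
Apply Lemma \ref{energy} with $\Pi=I$ to $(\operatorname{Re}\Psi,0)$ and $(\operatorname{Im}\Psi,0)$, add, and divide by $\lambda^2$. In the limit, the energy is comparable to $n^2$, and the integral of \eqref{err} is $O(\mathcal En^2)$. By \eqref{intE}, we have $c\le n(t)\le C$.

The linearization of \eqref{sys} at $u$ has the form
\[
(\mathcal Pw)_i=g_i^{\alpha\beta}\p^2_{\alpha\beta}w_i+\sum_jb_{ij}^\gamma\p_\gamma w_j.
\]
The part of $b^\gamma\xi_\gamma$ that comes from the quasi-linear terms is $O(\mathcal E)$, because $A\equiv0$. Using \eqref{dec} in the semi-linear part, we find along the ray
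\[
\mathcal M(t):=-\frac{b^\gamma\xi_\gamma}{2g_1^{0\beta}\xi_\beta}=B'_\om(\p_tu)+O(\mathcal E).
\]
By \eqref{intE} and \eqref{compare}, $\int_0^T\mathcal M\,dt=\mathcal I+O(1)$.

Suppose that $h_1\equiv h_2$, and let $U(t)\in\R^2$ solve $U'=\mathcal MU$. Then $\|\mathcal P(\Psi U)\|_{L^2}=O(\lambda^{1/2})$. By Liouville's formula for the determinant, we can choose $|U(0)|=1$ so that $|U(T)|\ge ce^\Gamma$. We put $U_\lambda=U$.

Suppose that $h_1\not\equiv h_2$, and let $U=(U_1,0)$, where $U_1'=\mathcal M_{11}U_1$ and $U_1(0)=1$. Again $|U(T)|\ge ce^\Gamma$. For a smooth complex function $k(t)$, put $U_\lambda=(U_1,\lambda^{-1}k)$. Then, in $L^2$,
\[
\mathcal P(\Psi U_\lambda)=\bigl(0,\ \lambda(ib_{21}^\gamma\xi_\gamma U_1-\mathcal Dk)\Psi\bigr)+O(\lambda^{1/2}),
\]
where the last term depends on $k$. By \eqref{sep}, the functions $\mathcal Dk$ are dense in $L^1(0,T)$. So we can let $k$ vary with $\lambda$ in such a way that $ib_{21}^\gamma\xi_\gamma U_1-\mathcal Dk\to0$ in $L^1(0,T)$. If it varies slowly enough, the last term remains $o(\lambda)$ and $U_\lambda\to U$ in $C^{\kappa+1}([0,T])$.

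In both cases, the real function
\[
w_\lambda=\e\rho^{1-\kappa}\lambda^{-\kappa}\operatorname{Re}(\Psi U_\lambda)
\]
satisfies
\[
\|\p w_\lambda(t)\|_{H^j}=O(\lambda^{j+1-\kappa})\quad(0\le j\le\kappa),\qquad\|\mathcal Pw_\lambda\|_{L^1(0,T;L^2)}=o(\lambda^{1-\kappa}).
\]

\emph{Step 4: the nonlinear solution.} Let $u_\lambda$ solve \eqref{sys} with the initial data of $u+w_\lambda$. Since $\p w_\lambda(0)\to0$ in $H^{\kappa-2}$, for large $\lambda$ this solution exists on $[0,T]$, and $\p u_\lambda\to\p u$ in $C^1$. The tame energy estimate then gives $\|\p u_\lambda(t)\|_{H^\kappa}=O(\lambda)$.

The function $u+w_\lambda$ solves \eqref{sys} up to the error
\[
\mathcal Pw_\lambda+O\bigl(|\p w_\lambda|(|\p w_\lambda|+|\p^2w_\lambda|)\bigr).
\]
The second term is $O(\lambda^{15/4-2\kappa})$ in $L^2$, so the error is $o(\lambda^{1-\kappa})$ in $L^1(0,T;L^2)$. Put $z_\lambda=u_\lambda-u-w_\lambda$. The energy inequality for the difference gives $\|\p z_\lambda(T)\|_{L^2}=o(\lambda^{1-\kappa})$. Since also $\|\p z_\lambda(T)\|_{H^\kappa}=O(\lambda)$, interpolation shows that
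\begin{equation}\label{z}
\|\p z_\lambda(T)\|_{H^{\kappa-1}}\to0.
\end{equation}

At $t=0$ we express the time derivatives by means of the equations. The derivatives of $u_\lambda-u$ of order less than $\kappa$ tend to zero in $L^2$, with supports in a fixed compact set. Those of order $\kappa$ have norm at most $C\e\rho^{1-\kappa}+o(1)$ and concentrate at $x(0)$, where the coefficients of the fields $Z$ are $O(\rho)$. Hence $W_\kappa(u_\lambda(0))\le C\e$ for large $\lambda$.

At $t=T$, by \eqref{boot}, there is a rotation field $\Omega=\Omega_{jk}$ with $|x_j\xi_k-x_k\xi_j|\ge c\rho$ at the end of the ray. The functions $\p_t\Omega^{\kappa-1}w_\lambda(T)$ tend weakly to zero in $L^2$, and their norms tend to
\[
2^{-1/2}\e\rho^{1-\kappa}\,\tau\,|x_j\xi_k-x_k\xi_j|^{\kappa-1}n(T)|U(T)|\ge c\e e^\Gamma.
\]
Together with \eqref{z}, this gives $\liminf W_\kappa(u_\lambda(T))\ge c\e e^\Gamma$. We take $\tilde u=u_\lambda$ with $\lambda$ large. \qed

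\end{document}
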